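\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\wPhi}{\widetilde{\Phi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Soliton resolution at small amplitude]{Soliton resolution at small amplitude \\ in the presence of a zero-energy resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe, to leading order and on the whole positive time axis, all small finite-energy solutions of focusing Klein-Gordon equations on the line, including the cubic, $\phi^4$ and Sine-Gordon models. We do the same for even perturbations of the soliton of the cubic equation on its center-stable manifold. In both problems the linearized operator has a zero-energy resonance. Let the perturbation have size $\delta$ in the energy norm. Outside a bounded set of times of measure $O(\delta^{-8})$, it is a sum of boundedly many moving wave packets, whose envelopes are multi-solitons of the cubic Schr\"odinger equation, and of a remainder which has only a small fraction of $\delta^2$ as its mass on any interval of length $\delta^{-2}$. Neither spatial decay of the data nor integrability of the equation is assumed. For the soliton, and for equations without a quadratic term, we deduce that the amplitude is eventually bounded, uniformly in space, by an explicit multiple of the energy of the perturbation. The Sine-Gordon breathers show that the constant is optimal in this class. The proof treats all virial functionals as derivatives of a single function of $(t,x)$, which we show to be convex up to a sublinear error.
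\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{KG}
\phi_{tt}-\phi_{xx}+\phi=f(\phi),\qquad x\in\R,
\end{equation}
where $f\in C^1(\R)$ is focusing at the origin:
\begin{equation}\label{hypf}
f(s)=as^2+bs^3+O(s^4),\qquad \Gamma:=3b+\tfrac{10}{3}a^2>0 .
\end{equation}
Examples are the cubic equation, $f(s)=s^3$, the Sine-Gordon equation, $f(s)=s-\sin s$, and the $\phi^4$ model around a vacuum, $f(s)=-\frac32s^2-\frac12s^3$. With $F(s)=\int_0^sf$ and $W(s)=\frac12s^2-F(s)$, the conserved energy is
\[
\mathcal E(\phi)=\int_\R \Big(\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi)\Big)dx .
\]
The cubic equation has the static soliton $Q(x)=\sqrt2\sech x$. We treat two cases together. In each of them $u$ is the perturbation and $\mathcal E_0$ is its energy.
\begin{itemize}
\item[(V)] \emph{The vacuum}: $f$ satisfies \eqref{hypf}, $u:=\phi$, and $\mathcal E_0:=\mathcal E(\phi)$.
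\item[(S)] \emph{The soliton}: $f(s)=s^3$, $\phi$ is even, $u:=\phi-Q$, and $\mathcal E_0:=\mathcal E(\phi)-\mathcal E(Q)$.
\end{itemize}
Our only assumption on the solution is
\begin{equation}\label{small}
\sup_{t\ge0}\|(u,u_t)(t)\|_{H^1\times L^2}\le\delta
\end{equation}
with $\delta$ small. In case (V) it holds for all small data, by conservation of energy. In case (S) it says that $\phi$ lies on the center-stable manifold of $Q$; see \cite{BJ,KMM2}. We ask what $u$ looks like after a long time.

\subsection{The resonance and its wave packets}
In case (V) the linearized operator is $\mathcal L_0=-\partial_x^2+1$, and constants are a resonance at the bottom of its spectrum. In case (S) it is $\mathcal L=\mathcal L_0-3Q^2$. On even functions $\mathcal L$ has the single eigenvalue $-3$, with normalized eigenfunction $Y=\frac{\sqrt3}{2}\sech^2x$, and it has the resonance
\[
R(x)=1-\tfrac32\sech^2x,\qquad \mathcal LR=R .
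\]
Thus in both cases long waves propagate as if there were no potential. Waves with energy of order $\delta^2$ are genuinely nonlinear when their amplitude is of order $\delta^2$ and their width is of order $\delta^{-2}$. Their envelope then obeys, formally,
\begin{equation}\label{NLS}
i\psi_T+\psi_{XX}+2|\psi|^2\psi=0 .
\end{equation}
To a solution of \eqref{NLS} and a velocity $|v|<1$ we associate the wave packet
\begin{equation}\label{packet}
\begin{gathered}
\mathcal B_v[\psi](t,x):=\eps\sqrt{8/\Gamma}\;\Re\Big(e^{-it'}\psi\big(\tfrac12\eps^2t',\eps x'\big)\Big),\qquad \eps:=\delta^2,\\
t'=\gamma(t-vx),\qquad x'=\gamma(x-vt),\qquad \gamma=(1-v^2)^{-1/2}.
\end{gathered}
\end{equation}
We denote by $\mathcal S$ the set of \emph{multi-solitons at rest} of \eqref{NLS}. These are the explicit $N$-soliton solutions, $N\geq0$, whose eigenvalues $i\kappa_1,\dots,i\kappa_N$ are distinct and purely imaginary \cite{ZS,SY}. They are smooth, quasi-periodic in time, and exponentially localized uniformly in time. For $N=1$ they are $2\kappa e^{4i\kappa^2T}\sech(2\kappa X)$, up to translation and phase. The general formula is recalled in Section \ref{secsupp}.

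\subsection{Some literature}
When the resonance is absent, or is removed by a symmetry, energy perturbations are well understood. For the nonlinearity $|\phi|^{q-1}\phi$, even solutions on the center-stable manifold scatter to the soliton if $q>5$, by Krieger-Nakanishi-Schlag \cite{KNS}, and converge to it locally if $q>3$, by Kowalczyk-Martel-Mu\~noz \cite{KMM2}. Small odd solutions decay locally for general odd nonlinearities \cite{KMM1}.

With a resonance, most results require data that are small in a weighted space. We refer to Delort \cite{De} for the vacuum, and to L\"uhrmann-Schlag \cite{LS} and the numerical study \cite{BCS} for the soliton. Such a hypothesis excludes the packets \eqref{packet} with $0\neq\psi\in\mathcal S$, whose $L^1$ norm is not small. For general energy perturbations, Palacios and Pusateri \cite{PP} proved that, on any bounded interval $I$,
\begin{equation}\label{PPest}
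\int_0^{\exp(c\delta^{-\beta})}\frac1{\langle t\rangle}\int_I\big(u_t^2+u_x^2+u^2\big)\,dx\,dt\lesssim\delta^2,\qquad \beta<4/3 .
\end{equation}
They also observed that, for general models, the periodic solutions of Sine-Gordon rule out $\beta>2$. Their paper is the starting point of ours.

The approximation of \eqref{KG} by \eqref{NLS} is classical for prepared data and times of order $\delta^{-4}$; see \cite{KSM,MNO}. Ifrim and Tataru \cite{IT} obtained space-time bounds on longer polynomial time scales for focusing cubic flows of Schr\"odinger type. Resolution into solitons is known for localized solutions of the integrable equations \eqref{NLS} and Sine-Gordon \cite{BJM,CLL}. For non-integrable $f$, the packets \eqref{packet} were found in \cite{DHN}. They are expected to lose energy at an exponentially small rate; see Segur-Kruskal \cite{SK} and Gomide-Guardia-Seara-Zeng \cite{GGSZ}. The result closest to ours is that of Kowalczyk and Martel \cite{KM}, who decompose \emph{time-periodic} solutions of small energy into decoupled solitons of \eqref{NLS}.

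\subsection{Main results}
Our first theorem states that multi-soliton packets are, to leading order, the only structures that persist.

\begin{thm}\label{thm1}
For every $\eta>0$ there are $\delta_0>0$, $C>0$, $v_*<1$ and a finite set $\mathcal S_\eta\subset\mathcal S$ with the following property. Let $u$ be as in {\rm(V)} or {\rm(S)}, and assume \eqref{small} with $\delta\le\delta_0$. Then there is a set $\mathcal Z\subset[0,\infty)$, which is a union of at most $C\delta^{-4}$ intervals of length at most $C\delta^{-4}$, such that for every $t_0\in[0,\infty)\setminus\mathcal Z$ one can write
\begin{equation}\label{decomp}
u(t,x)=\sum_{j=1}^J\mathcal B_{v_j}[\psi_j](t-t_0,x-x_j)+h(t,x),
\end{equation}
where $0\le J\le C$, $\psi_j\in\mathcal S_\eta$, $|v_j|\le v_*$, $|x_j-x_k|\ge(\eta\delta^2)^{-1}$ for $j\ne k$, and at time $t=t_0$
\begin{equation}\label{remainder}
\sup_{y\in\R}\int_{|x-y|\le\delta^{-2}}h^2\,dx+\sum_{j=1}^J\int_{|x-x_j|\le(\eta\delta^2)^{-1}}\big(h_t^2+h_x^2+h^2\big)\,dx\le\eta\,\delta^2 .
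\end{equation}
In particular, the decomposition holds at all sufficiently large times.
\end{thm}

Assumption \eqref{small} bounds the amplitude of $u$ by $\delta$. The second theorem shows that the amplitude eventually drops to $O(\delta^2)$, on the whole line and with no averaging in time.

\begin{thm}\label{thm2}
Consider case {\rm(S)}, or case {\rm(V)} with $a=0$. For every $\eta>0$ there is $\delta_0>0$ such that \eqref{small} with $\delta\le\delta_0$ implies
\begin{equation}\label{supbound}
\limsup_{t\to\infty}\|u(t)\|_{L^\infty(\R)}\le\sqrt{\Gamma/8}\;\mathcal E_0+\eta\,\delta^2 .
\end{equation}
In particular, on the center-stable manifold of the cubic soliton,
\[
\limsup_{t\to\infty}\|\phi(t)-Q\|_{L^\infty(\R)}\le\sqrt{3/8}\,\big(\mathcal E(\phi)-\mathcal E(Q)\big)+\eta\,\delta^2 .
\]
\end{thm}

\begin{rem}[Sharpness]
For Sine-Gordon, $\sqrt{\Gamma/8}=1/4$. The breather of energy $16\kappa$ has amplitude $4\arcsin\kappa$, so the constant in \eqref{supbound} cannot be lowered in this class of equations. An exceptional set of times is needed in Theorem \ref{thm1}, because finite-energy waves can focus or collide arbitrarily late. We do not claim that the bound $O(\delta^{-8})$ on its measure is optimal.
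\end{rem}

\begin{rem}[Limitations]
We do not prove asymptotic stability of $Q$. The errors in \eqref{remainder} and \eqref{supbound} are small relative to $\delta^2$, but we do not show that they tend to zero as $t\to\infty$. The parameters in \eqref{decomp} may depend on $t_0$. For the cubic and $\phi^4$ equations one expects the packets to disappear in the end, after times exponentially large in $\delta^{-2}$. This cannot follow from \eqref{hypf} alone, since it is false for Sine-Gordon.
\end{rem}

\begin{rem}[The exponent in \eqref{PPest}]
In case (V), our basic virial estimate also gives \eqref{PPest} with the optimal exponent $\beta=2$; see Remark \ref{rembeta}.
\end{rem}

\section{Ideas of the proof}

Errors in the Schr\"odinger approximation accumulate, so we never follow the solution over a long interval. We show instead that it cannot emit much radiation very often, and then we classify what it looks like when it does not.

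\medskip\noindent
{\it Step 1: A potential for the virial functionals.}
Conservation of energy and momentum makes the stress-energy tensor the cofactor matrix of the Hessian of a function $\Phi(t,x)$. This is Airy's stress function; see Serre \cite{Se} for its relation to convexity. Localized momenta are averages of $\Phi_t$. In the focusing case $\Phi$ need not be convex. However, at a point where a flat parabola touches $\Phi$ from above, the energy density $\Phi_{xx}$ is small, and so the focusing terms are small too. A maximum principle, in the spirit of \cite{Ko}, then shows that $\Phi$ is convex up to an error $(1+\eps^2\ell)^{2/3}$ on segments of length $\ell$ (Section \ref{secconv}).

\medskip\noindent
{\it Step 2: Counting the exceptional times.}
Emission of radiation bends the graph of $\Phi$ in every direction. As in Alexandrov's theory of convex functions, distant points of this kind have well separated slopes. Since $\nabla\Phi$ is bounded by the energy, there are only finitely many of them. Through any other point there passes a long line on which $\Phi$ is almost affine (Section \ref{seccount}).

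\medskip\noindent
{\it Step 3: Rigidity.}
In the rest frame of such a line, the envelope converges as $\delta\to0$ to a solution of \eqref{NLS} whose mass spreads no faster than $T^{2/3}$. In Section \ref{secrig} we show that such a solution is a limit of elements of $\mathcal S$. We use a positive local conservation law for the Jost solution, related to those of \cite{HKV}. Limits of reflectionless potentials are familiar from the self-adjoint theory \cite{Ma,Re}.

\medskip\noindent
{\it Step 4: Convergence of the envelope.}
The convergence is proved in Section \ref{secprof} away from the soliton. In Section \ref{seccore} it is proved at the soliton, with the Darboux transformation used in \cite{PP,LS}; see also \cite{KMM2}. The two theorems follow in Sections \ref{secthm1} and \ref{secthm2}.

\subsection{Notation}
We write $\Box=\partial_t^2-\partial_x^2$, $\vec u=(u,u_t)$, $\langle s\rangle=(1+s^2)^{1/2}$ and $c_\Gamma=\sqrt{8/\Gamma}$. The norm of $\vec u$ is that of $H^1\times L^2$. In Sections \ref{secconv}--\ref{seccore} we only use that $\eps$ is small and that $\|\vec u(t)\|^2\lesssim\eps$ for $t\ge0$. Implicit constants may depend on $f$. Local conservation laws hold in the sense of distributions; they follow by regularization, since $f(\phi)\in C_tL^2_x$.

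\section{Virial identities and convexity}\label{secconv}

\subsection{The potential}
The densities
\[
\e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad \p=-\phi_t\phi_x,\qquad \mathsf s=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi)
\]
satisfy $\e_t+\p_x=0$ and $\p_t+\mathsf s_x=0$. Hence there is a function $\Phi$ with
\begin{equation}\label{defPhi}
\Phi_x=\tfrac12\mathcal E_0-\int_x^\infty\e,\qquad \Phi_t=\int_x^\infty\p,
\end{equation}
and $(\Phi_{tt},\Phi_{tx},\Phi_{xx})=(\mathsf s,-\p,\e)$. These relations are preserved if $\phi$ and $\Phi$ are composed with the same Lorentz boost. For a vector $\omega=(\omega_0,\omega_1)$,
\begin{equation}\label{hess1}
\partial_\omega^2\Phi=\tfrac14\sum_\pm(\omega_0\pm\omega_1)^2(\phi_t\pm\phi_x)^2-(\omega_0^2-\omega_1^2)W(\phi).
\end{equation}
The equation also gives
\begin{equation}\label{equip}
\tfrac12\Box(\phi^2)=\phi_t^2-\phi_x^2-\phi^2+\phi f(\phi).
\end{equation}
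Therefore, with $D=\partial_x+v\partial_t$ and $g(s)=F(s)-\frac12sf(s)=-\frac a6s^3+O(s^4)$,
\begin{equation}\label{hess2}
(\partial_t+v\partial_x)^2\Phi=(D\phi)^2+(1-v^2)\big(\tfrac14\Box(\phi^2)+g(\phi)\big).
\end{equation}
Where $\phi$ is small we have $W(\phi)\approx\phi^2$ and $|\p|\le\e-W(\phi)$. There the usual energy inequality on domains of dependence holds.

In case (S) we use \eqref{defPhi} only for $x\ge\eps^{-1/2}$, where $\phi$ is small, and we extend $\Phi$ by
\[
\Phi(t,x):=\Phi\big(t,\max(|x|,\eps^{-1/2})\big).
\]
The relative energy density
\[
\e^\natural:=\e(\phi)-\e(Q)-(Q'u)_x=\tfrac12\big(u_t^2+u_x^2+u^2-3Q^2u^2\big)-Qu^3-\tfrac14u^4
\]
satisfies $\e^\natural_t=(u_tu_x)_x$, and $\Phi_x=\int_0^x\e^\natural+O(e^{-x})$ for $x\ge\eps^{-1/2}$. Thus in both cases
\begin{equation}\label{Lip}
|\nabla\Phi|\lesssim\eps\qquad\text{on }[0,\infty)\times\R .
\end{equation}

\subsection{A localized virial estimate}

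\begin{lem}\label{lemvir}
Let $r\ge1$, $|v|\le1$ and $\chi=\theta^8$, where $0\le\theta\in C_c^2(\R^2)$ and $|\nabla^k\theta|\lesssim r^{-k}$ for $k=0,1,2$. Let $\Omega$ be the $10r$-neighborhood of $\supp\theta$. Let $\phi$ solve \eqref{KG} in $\Omega$, and assume that $\int(\phi_t^2+\phi_x^2+\phi^2)dx\le\mu$ on every horizontal segment of length $r$ in $\Omega$. If $\mu$ is small enough, then
\[
\iint\chi\,(\partial_t+v\partial_x)^2\Phi\ge\frac12\iint\chi(D\phi)^2-C(\mu^2+r^{-2})\iint_\Omega(\phi_t^2+\phi_x^2+\phi^2).
\]
\end{lem}

\begin{proof}
Let $\mathcal R$ denote any quantity bounded by a multiple of the last term. Note that $|\phi|\lesssim\mu^{1/2}$ within distance $9r$ of $\supp\theta$. The term $\Box(\phi^2)$ in \eqref{hess2} contributes $\mathcal R$.

\smallskip\noindent
{\it The quartic term.} Cut a line tangent to $D$ into segments of horizontal length $r$. On those that meet $\supp\theta$, the energy inequality gives $\int\phi^2\lesssim\int(\e-v\p)\lesssim\mu$. With $k=\theta^4\phi$, Sobolev's inequality on each segment yields
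\[
\int\chi\phi^4\lesssim\mu\int\big(|k||Dk|+r^{-1}k^2\big).
\]
Integrating over the lines we obtain, for any fixed $\vartheta>0$,
\begin{equation}\label{quartic}
\iint\chi\phi^4\le\vartheta\iint\chi(D\phi)^2+\mathcal R .
\end{equation}

\smallskip\noindent
{\it The cubic term.} It remains to bound $\gamma^{-2}\iint\chi\phi^3$. If $\gamma\ge r^{3/4}$ this is $\mathcal R$, because $r^{-3/2}\mu^{1/2}\le r^{-2}+\mu^2$. Assume then that $\rho:=\gamma/r\le r^{-1/4}$. Let a subscript $s\in[-\pi,\pi]$ denote translation by $s\gamma(1,v)$. Since $\Box=\gamma^2(\partial_t+v\partial_x)^2-\gamma^2D^2$,
\begin{equation}\label{half}
\phi+\phi_\pi=\int_0^\pi\sin s\;\big(\gamma^2D^2\phi+f(\phi)\big)_s\,ds .
\end{equation}
With $q=\phi^2-\phi\phi_\pi+\phi_\pi^2$ we write
\[
2\iint\chi\phi^3=\iint\chi q\,(\phi+\phi_\pi)+\iint(\chi-\chi_{-\pi})\phi^3 .
\]
We insert \eqref{half} and integrate one $D$ by parts. As $\rho^8\le r^{-2}$, we have
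\[
\chi_s\lesssim\chi+r^{-2},\qquad |\chi_s-\chi|\lesssim\rho\chi^{1/2}+r^{-2},\qquad \gamma|D\chi|\lesssim\rho\chi^{1/2}.
\]
Young's inequality then gives
\[
\Big|\iint\chi\phi^3\Big|\lesssim\mu^{1/2}\gamma^2\iint_\Omega(\chi+r^{-2})(D\phi)^2+\iint\chi\phi^4+\rho^2\iint_\Omega\phi^2 .
\]
We divide by $\gamma^2$ and conclude with \eqref{quartic}.
\end{proof}

\begin{rem}\label{rembeta}
In case (V), take $v=0$, and let $\chi$ be a cutoff to $|t|\le T$, $|x|\le r$, where $T$ is large and $r=\min(T^{1/3},\eps^{-1})$. By \eqref{Lip}, $|\iint\chi\Phi_{tt}|\lesssim\eps r$. Hence the time average of $\int_{|x|\le r}u_x^2$ is $O(\eps r^{-2})$, and that of $\sup_{|x|\le r}u^2$ is $O(\eps/r)$. Using \eqref{equip} for $u_t$, we get
\[
\frac1T\int_0^T\int_I(u_t^2+u_x^2+u^2)\,dx\,dt\lesssim\delta^2T^{-1/3}+\delta^4 .
\]
Summation over dyadic $T$ gives \eqref{PPest} with $\beta=2$.
\end{rem}

\subsection{Monotonicity near the soliton}
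In case (S), let $\alpha(t)=\langle u(t),Y\rangle$. Then
\begin{equation}\label{alpha}
\ddot\alpha=3\alpha+O\Big(\int Yu^2\Big),\qquad\text{and so}\qquad \tfrac12\partial_t^2(\alpha^2)\ge2\alpha^2-C\Big(\int Yu^2\Big)^2 .
\end{equation}
For even $k$ we have $\langle\mathcal Lk,k\rangle\ge c\|k\|_{H^1}^2-C\langle k,Y\rangle^2$. Let $\theta_y(x)=\theta(x/y)$, where $0\le\theta\le1$ is smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. We take $k=\theta_yu$ and use $\int\theta_y^2u_x^2=\int k_x^2+\int\theta_y\theta_y''u^2$. For $y\ge1$ this gives
\begin{equation}\label{coer}
\int\theta_y^2\,\e^\natural\ge c\|\theta_y\vec u\|^2-C\alpha^2-C\eps y^{-2}.
\end{equation}

\begin{lem}\label{lemmono}
In case {\rm(S)}, $\Phi_x(t,x)\ge-C\eps x^{-2}$ for $x\ge2\eps^{-1/2}$. Consequently,
\begin{equation}\label{mono}
\Phi(t,x)\le\Phi(t,x')+C\qquad\text{if }|x|\le|x'| .
\end{equation}
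\end{lem}

\begin{proof}
Let $y=x/2$. Since $\e^\natural\ge0$ far from the origin, \eqref{coer} gives
\[
\Phi_x(\cdot,y)\ge c\|\theta_y\vec u\|^2-C\alpha^2-C\eps y^{-2}.
\]
We average in time against a smooth bump adapted to $[t,t+y]$. By \eqref{alpha}, the average of $\alpha^2$ is at most that of $C\eps\|\theta_yu\|_{L^2}^2+C\eps y^{-2}$. Hence $\Phi_x(t_1,y)\ge-C\eps y^{-2}$ for some $t_1\in[t,t+y]$. The energy inequality gives $\Phi_x(t,2y)\ge\Phi_x(t_1,y)$. Finally, \eqref{mono} follows by integration and \eqref{Lip}.
\end{proof}

\subsection{Approximate convexity}

\begin{prop}\label{propconv}
Let $z_0,z_1\in[0,\infty)\times\R$ and $0\le s\le1$. In both cases,
\[
\Phi\big((1-s)z_0+sz_1\big)\le(1-s)\Phi(z_0)+s\Phi(z_1)+C\big(1+\eps^2|z_1-z_0|\big)^{2/3}.
\]
\end{prop}

\begin{proof}
Let $r=\eps^{-1}(1+\eps^2|z_1-z_0|)^{1/3}$, so that the allowed error is $O(\eps^2r^2)$. By \eqref{Lip}, points may be moved by $O(r)$ at no cost. In case (S), \eqref{mono} lets us replace the space coordinates of $z_0,z_1$ by their absolute values. After a translation we may then assume that the segment lies in $\{x\ge300r\}$.

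If the segment is not timelike, $\Phi$ is convex on it by \eqref{hess1}. Otherwise write it as $x=x(t)$, $t_0\le t\le t_1$, with $\dot x=v$ and $|v|<1$. We may assume $t_1-t_0\ge100r$. Let $l(t)$ be the affine function with $l(t_i)=\Phi(z_i)$. Let $\overline\Phi$ be the convolution of $\Phi$ with $r^{-2}\theta^8(\cdot/r)$, where $\theta\ge0$ is smooth, supported in the unit disc, and $\iint\theta^8=1$. For a large constant $K$, consider
\[
H(t,x)=\overline\Phi(t,x)-l(t)-r^{-2}(x-x(t))^2-Kr^{-4}(t-t_0)(t_1-t)
\]
on the strip $t_0+20r\le t\le t_1-20r$, restricted to $x\ge200r$ in case (S). By \eqref{Lip}, $H$ attains its maximum at a point $(t_*,x_*)$, and $H\le C\eps^2r^2$ on the two horizontal sides. Moreover $r^{-4}(t_1-t_0)^2\le\eps^2r^2$. It is therefore enough to show that $(t_*,x_*)$ lies on a horizontal side.

Suppose it does not. In case (S), Lemma \ref{lemmono} gives $H_x>0$ on $x=200r$, so the maximum is interior. We claim that
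\begin{equation}\label{lowdens}
\overline\Phi_x(t_*,x_*+50r)-\overline\Phi_x(t_*,x_*-50r)\lesssim r^{-1}.
\end{equation}
Indeed, as long as $(t_*,x_*+y)$ is in the domain, maximality gives
\[
\overline\Phi(t_*,x_*+y)\le\overline\Phi(t_*,x_*)+y\,\overline\Phi_x(t_*,x_*)+r^{-2}y^2 .
\]
Since $\overline\Phi$ is convex in $x$, the choices $y=\pm100r$ give \eqref{lowdens}. The choice $y=-100r$ is unavailable only in case (S) with $x_*<300r$. But then $\overline\Phi_x(t_*,x_*)=2r^{-2}(x_*-x(t_*))\le0$, and the lower bound of Lemma \ref{lemmono} replaces it.

By \eqref{lowdens}, the energy in $|x-x_*|\le49r$ is $O(r^{-1})$ at some time within $r$ of $t_*$. Hence the energy in $|x-x_*|\le20r$ is $O(r^{-1})$ whenever $|t-t_*|\le20r$. Lemma \ref{lemvir} with $\mu\approx r^{-1}$ yields
\[
(\partial_t+v\partial_x)^2\overline\Phi(t_*,x_*)\ge-Cr^{-4},
\]
with $C$ independent of $K$. At an interior maximum of $H$, the left-hand side is at most $-2Kr^{-4}$. This is a contradiction if $K\geq C$.
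\end{proof}

\section{The exceptional times}\label{seccount}

Let $\wPhi(z):=\Phi(\eps^{-2}z)$. This function has Lipschitz constant $O(\eps^{-1})$, and it is convex up to an error $C\langle\ell\rangle^{2/3}$ on segments of length $\ell$. For a unit vector $\omega$, the difference quotients at two lengths $s\le s'\le2s$, with $s\geq1$, are therefore ordered up to an error $Cs^{-1/3}$. Summing over dyadic scales, we obtain
\begin{equation}\label{slopes}
\frac{\wPhi(z+s\omega)-\wPhi(z)}{s}\le\frac{\wPhi(z+s'\omega)-\wPhi(z)}{s'}+Cs^{-1/3}\qquad\text{for all }1\le s\le s',
\end{equation}
provided that the points have nonnegative time coordinate.

Let $\Lambda$ be large. A point $z$ with time coordinate at least $2\Lambda$ is called \emph{$\Lambda$-flat} if there is a unit vector $\omega$ such that
\begin{equation}\label{flat}
\wPhi(z+\Lambda\omega)+\wPhi(z-\Lambda\omega)-2\wPhi(z)\le\Lambda^{3/4}.
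\end{equation}

\begin{lem}\label{lemcount}
The time coordinates of the points that are not $\Lambda$-flat are covered by $O(\Lambda^{1/2}\eps^{-2})$ intervals of length $4\Lambda$.
\end{lem}

\begin{proof}
Let $z$ be such a point, with time coordinate at least $2\Lambda$, and let $k(\zeta)=\wPhi(z+\zeta)-\wPhi(z)$. Consider a convex combination $\sum_{i=1}^3\mu_i\zeta_i=0$ of points of the circle $|\zeta|=2\Lambda$, with $\mu_1\ge\frac13$. Write $\zeta_1=2\Lambda\omega$. The barycenter of $\zeta_2$ and $\zeta_3$ is $\zeta'=-\frac{\mu_1}{1-\mu_1}\zeta_1$, and $\Lambda\le|\zeta'|\le2\Lambda$. We use approximate convexity on $[\zeta_2,\zeta_3]$, $[0,\zeta_1]$ and $[0,\zeta']$:
\begin{align*}
\sum\mu_ik(\zeta_i)&\ge\mu_1k(\zeta_1)+(1-\mu_1)k(\zeta')-C\Lambda^{2/3}\\
&\ge2\mu_1\big(k(\Lambda\omega)+k(-\Lambda\omega)\big)-C\Lambda^{2/3}\ge\tfrac12\Lambda^{3/4}.
\end{align*}
By Carath\'eodory's theorem, the convex envelope of the restriction of $k$ to the circle is at least $\frac12\Lambda^{3/4}$ at the origin. Let $G_z$ be a subgradient of the envelope there. Then $k(\zeta)\ge G_z\cdot\zeta+\frac12\Lambda^{3/4}$ on the circle, and in particular $|G_z|\lesssim\eps^{-1}$. By \eqref{slopes},
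\[
\wPhi(z')-\wPhi(z)\ge G_z\cdot(z'-z)+\tfrac18\Lambda^{-1/4}|z'-z|\qquad\text{whenever }|z'-z|\ge2\Lambda .
\]
If $z'$ is another such point, we exchange $z$ and $z'$ and add the two inequalities. This gives $|G_z-G_{z'}|\ge\frac14\Lambda^{-1/4}$. Hence a $2\Lambda$-separated family of such points has $O(\Lambda^{1/2}\eps^{-2})$ elements. A maximal family provides the covering.
\end{proof}

\begin{lem}\label{lemflat}
Assume \eqref{flat}, possibly with $2\Lambda^{3/4}$ on the right. Then there is $g_0\in\R$ such that
\begin{equation}\label{linear}
\big|\wPhi(z'+s\omega)-\wPhi(z')-g_0s\big|\lesssim\langle s\rangle^{2/3}+\Lambda^{-1/4}|s|
\end{equation}
for $|s|\le\Lambda$ and $|z'-z|\le\eps\Lambda^{3/4}$.
\end{lem}

\begin{proof}
Let $g_0$ be the slope of the chord from $z-\Lambda\omega$ to $z+\Lambda\omega$, and let $k(s)$ be the quantity to be estimated. The hypothesis and the Lipschitz bound give $k(\pm\Lambda)\le C\Lambda^{3/4}$. The upper bound for $k$ follows from \eqref{slopes} if $|s|\ge1$, and then from approximate convexity if $|s|\le1$. The lower bound follows from $k(s)+k(-s)\ge-C\langle s\rangle^{2/3}$.
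\end{proof}

\section{Rigidity for the Schr\"odinger equation}\label{secrig}

\begin{prop}\label{proprig}
Let $\psi\in L^\infty(\R;L^2)\cap C(\R;L^2_{\rm loc})$ solve \eqref{NLS}. Assume that, for all $L\ge1$ and $T\in\R$,
\begin{align}
\iint_{|T|\le L^{3/4},\,|X|\le L}|\psi_X|^2\,dX\,dT&\le CL^{3/4},\label{H1}\\
\int_{|X|\ge2L}|\psi(T)|^2\,dX&\le\int_{|X|\ge L}|\psi(0)|^2\,dX+C\langle T\rangle^{2/3}L^{-1}.\label{H2}
\end{align}
Then $\psi$ is smooth and $|\psi|\le\frac12\|\psi(0)\|_{L^2}^2$. Moreover, there are $\psi_k\in\mathcal S$ such that $\psi_k\to\psi$ locally uniformly and $\psi_k(0)\to\psi(0)$ in $L^2(\R)$.
\end{prop}

\begin{proof}
Let $\sigma_3=\operatorname{diag}(1,-1)$ and $\lambda=\xi+i\kappa$ with $\kappa>0$. Equation \eqref{NLS} is equivalent to $\mathbf A_T-\mathbf B_X+[\mathbf A,\mathbf B]=0$, where
\[
\Psi=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},\qquad \mathbf A=-i\lambda\sigma_3+\Psi,\qquad \mathbf B=-2i\lambda^2\sigma_3+2\lambda\Psi+i\sigma_3(\Psi_X+|\psi|^2).
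\]

\smallskip\noindent
{\it Step 1: Jost solutions.}
The equation $m_X=(\mathbf A+i\lambda)m$ reads
\begin{equation}\label{jost}
\partial_Xm_1=\psi m_2,\qquad \partial_Xm_2=2i\lambda m_2-\bar\psi m_1,\qquad\text{so that}\qquad \partial_X|m|^2=-4\kappa|m_2|^2 .
\end{equation}
Its forward evolution is a contraction. If $m(X')=(1,0)$, Young's inequality gives
\[
\|m_2\|_{L^2(X',X)}\le(2\kappa)^{-1}\|\psi\|_{L^2(X',X)},\qquad |m_1(X)-1|\le(2\kappa)^{-1}\|\psi\|_{L^2(X',X)}^2 .
\]
Hence these solutions converge as $X'\to-\infty$. The limit, still denoted by $m$, is holomorphic in $\lambda$, satisfies $|m|\le1$, and tends to $(1,0)$ at $-\infty$. In the same way there is a solution of $m^+_X=(\mathbf A-i\lambda)m^+$ with $|m^+|\le1$ that tends to $(0,1)$ at $+\infty$. Let $M$ be the matrix with columns $m,m^+$, and let $d(\lambda)=\det M$, which does not depend on $X$. Then $m\to(d,0)$ as $X\to+\infty$, and
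\begin{equation}\label{trace}
1-|d(\lambda)|^2\le\kappa^{-1}\|\psi(T)\|_{L^2}^2,\qquad M\to I\quad\text{as }\kappa\to\infty .
\end{equation}

\smallskip\noindent
{\it Step 2: Time evolution.}
Let $Z(T;X,X')$ be the transfer matrix of $\partial_X-\mathbf A$. For almost all $X,X'$,
\[
\partial_TZ=\mathbf B(T,X)Z-Z\,\mathbf B(T,X').
\]
To see this, mollify $\mathbf A$ and $\mathbf B$. Both are in $L^2_{\rm loc}(\R^2)$, so the error in the compatibility condition tends to zero in $L^1_{\rm loc}$. By \eqref{H1} we can let $X'\to\pm\infty$ along sequences on which $\psi$ and $\psi_X$ tend to zero in $L^2_{\rm loc}(dT)$. The contraction property then gives $m_T=(\mathbf B+2i\lambda^2)m$ and $m^+_T=(\mathbf B-2i\lambda^2)m^+$. In particular $d$ does not depend on $T$. Moreover,
\begin{equation}\label{entire}
M(T,X;\lambda)\,e^{-i(\lambda X+2\lambda^2T)\sigma_3}\,M(0,0;\lambda)^{-1}\quad\text{is entire in $\lambda$, with determinant }1 .
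\end{equation}
Indeed, for almost every $X_1$ this is the transfer matrix of the Lax pair along the polygonal path through $(0,0)$, $(0,X_1)$, $(T,X_1)$ and $(T,X)$.

\smallskip\noindent
{\it Step 3: The spectrum is at rest.}
Fix $\lambda$ with $d(\lambda)\ne0$, and put $\nu=-\log|m|$. As a function of $X$, it increases from $0$ to $\nu_\infty=-\log|d(\lambda)|$. By \eqref{jost}, $\nu_X=2\kappa|m_2|^2/|m|^2$. The Hermitian part of $\mathbf B+2i\lambda^2$ is $\operatorname{diag}(0,-8\xi\kappa)+2i\kappa\Psi$. Therefore
\begin{equation}\label{transport}
|\nu_T-4\xi\nu_X|\le(8\kappa\,\nu_X)^{1/2}|\psi| .
\end{equation}
Let $L\to\infty$. By \eqref{H2}, the mass of $\psi(T)$ in $|X|\ge L/2$ tends to zero uniformly for $0\le T\le L^{5/4}$. Since $|m_2|\le e^{-2\kappa|\cdot|}*|\psi|$, the same is true of $\int_{|X|\ge L}|m_2|^2$. By \eqref{jost}, $\int_{-L}^L\nu_X\,dX\to\nu_\infty$ uniformly in these $T$. We integrate \eqref{transport} over $[0,L^{5/4}]\times[-L,L]$ and divide by $L^{5/4}$. The term $\nu_T$ disappears in the limit, because $\nu$ is bounded. Hence $4|\xi|\nu_\infty\le(8\kappa\nu_\infty)^{1/2}\|\psi\|_{L^\infty L^2}$, that is,
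\begin{equation}\label{key}
-\log|d(\xi+i\kappa)|\le\frac{\kappa}{2\xi^2}\,\|\psi\|_{L^\infty L^2}^2 .
\end{equation}
Since $d\not\equiv0$, this holds for all $\xi\ne0$ by continuity.

\smallskip\noindent
{\it Step 4: Conclusion.}
By \eqref{key}, the zeros of $d$ are purely imaginary and $|d|=1$ on $\R\setminus\{0\}$. The columns of $M$ have norm at most $1$, so its boundary values are unitary. Thus $M(T,X;\cdot)$ is an inner function. By \eqref{trace} and \eqref{key}, $M^{-1}$ is bounded near $\infty$ and near each point of $\R\setminus\{0\}$. The reflection $M(\lambda)=(M(\bar\lambda)^*)^{-1}$ therefore extends $M$ holomorphically across these points, and
\[
M=I+\lambda^{-1}M_1+O(\lambda^{-2})\qquad\text{as }\lambda\to\infty .
\]
From $M_X=-i\lambda[\sigma_3,M]+\Psi M$ we find $\psi=2i(M_1)_{12}$. With this substitution, the equation becomes a polynomial differential equation for the restriction of $M$ to a large circle. Hence $\psi$ is smooth in $X$, with bounded derivatives, and by \eqref{NLS} it is smooth.

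Let $s_0=\frac14\|\psi(0)\|_{L^2}^2$. By Lemma \ref{lempot} and \eqref{trace}, $M(0,0;\cdot)$ is a limit of products $\Theta_k$ of the form \eqref{BP} with $\sum\kappa_j\le s_0$. Let $\Theta_k(T,X;\cdot)$ and $\psi_k\in\mathcal S$ be the associated functions from Section \ref{secsupp}. All these products and their inverses are uniformly bounded for $|\lambda|\ge2s_0+1$.

Let $(T_k,X_k)\to(T,X)$, and let $\widetilde M$ be a limit point of $\Theta_k(T_k,X_k;\cdot)$ near $\lambda=\infty$. Entire functions that converge on all large circles converge everywhere. Hence \eqref{entire} holds with $\widetilde M$ in place of $M(T,X;\cdot)$. It follows that $\widetilde M\,M(T,X;\cdot)^{-1}$ is entire. It equals $I$ at infinity, and so it equals $I$. Comparing the coefficients of $\lambda^{-1}$, we get $\psi_k(T_k,X_k)\to\psi(T,X)$.

Thus $\psi_k\to\psi$ locally uniformly. By \eqref{solbounds}, $|\psi_k|\le2s_0$ and $\|\psi_k(0)\|_{L^2}\le\|\psi(0)\|_{L^2}$. The first bound gives the estimate on $|\psi|$. The second gives the convergence in $L^2$.
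\end{proof}

\section{Profiles at flat points}\label{secprof}

Consider a sequence of solutions $u_n$, with $\eps=\eps_n\to0$. Let $(t_n,x_n)$ be points such that $z_n=\eps^2(t_n,x_n)$ is $\Lambda_n$-flat, with $\Lambda_n\to\infty$.

\begin{prop}\label{propprof}
Along a subsequence, one of the following holds.
\begin{itemize}
\item[(i)] For all $K$, \ $\eps^{-1}\int_{|x-x_n|\le K/\eps}u_n(t_n)^2\,dx\to0$.
\item[(ii)] There are $v_n\to v\in(-1,1)$ and $\psi$ as in Proposition \ref{proprig} such that the functions $h_n=u_n(t_n+\cdot,x_n+\cdot)-\mathcal B_{v_n}[\psi]$ satisfy, for all $K$,
\[
\eps^{-1}\int_{|x|\le K/\eps}\big((\partial_th_n)^2+(\partial_xh_n)^2+h_n^2\big)(0,x)\,dx\to0 .
\]
\end{itemize}
\end{prop}

We may assume that the directions $\omega_n$ in \eqref{flat} converge to some $\omega$, and that $x_n\ge0$ in case (S). In this section we treat case (V), and case (S) with $\eps x_n\to\infty$. In the regions we consider, $\phi$ and $u$ then differ by an exponentially small amount. We often omit the index $n$.

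\subsection{Directions that are not timelike}
Assume $|\omega_0|\le|\omega_1|$ and, say, $\omega_0\omega_1\ge0$. By \eqref{hess1},
\[
\partial_{\omega_n}^2\Phi\ge\tfrac15(\phi_t+\phi_x)^2-o(1)\,\e .
\]
Let $\chi$ be a smooth cutoff to a rectangle centered at $(t_n,x_n)$, of length $S/\eps$ in the direction $\omega_n$ and of width $K/\eps$. By \eqref{linear}, $|\iint\chi\,\partial_{\omega_n}^2\Phi|\lesssim K/S$ for large $n$. We let $n\to\infty$ and then $S\to\infty$. This shows that $\iint(\phi_t+\phi_x)^2\to0$ on every square of side $K/\eps$ centered at $(t_n,x_n)$. On such squares $\iint\e\lesssim K$. By \eqref{equip}, also $\iint\phi^2\to0$, and hence $\iint(\e-\p)\to0$.

For a smooth cutoff $\theta\ge0$, the conservation laws show that $\eps^{-1}\int\theta(\eps(x-x_n))(\e-\p)\,dx$ is a uniformly Lipschitz function of $\eps t$. Therefore it tends to zero at $t=t_n$. As $\e-\p\gtrsim\phi^2$, we obtain (i).

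\subsection{Lines that meet the soliton}
From now on $\omega$ is timelike. In case (S), suppose that the line $z_n+\R\omega_n$ meets the axis $\{x=0\}$ at a bounded distance from $z_n$. Let $z'=\eps^2(t_n,x_n+2K/\eps)$. Then $z'=y+s\omega_n$ with $y$ on the axis, and $s=O(1)$ for large $n$. Here and below, $O(1)$ does not depend on $K$.

By \eqref{linear}, $\wPhi(y\pm s\omega_n)=\wPhi(y)\pm g_0s+O(1)$. Let $y_\pm$ be the projections of $y\pm s\omega_n$ on the axis. Approximate convexity and \eqref{mono} give
\[
\wPhi(y_+)\ge2\wPhi(y)-\wPhi(y_-)-O(1)\ge2\wPhi(y)-\wPhi(y-s\omega_n)-O(1)\ge\wPhi(z')-O(1).
\]
By \eqref{mono} again, $\Phi(t_n,x_n+2K/\eps)\le\Phi(t_n,x_n+K/\eps)+O(1)$. Hence $\Phi_x(t_n,x_n+K/\eps)\le C\eps/K$. By Lemma \ref{lemmono}, the energy in $[1/\eps,x_n+K/\eps]$ is $O(\eps/K+\eps^3)$. Since $K$ is arbitrary, (i) holds.

\subsection{The Schr\"odinger limit}\label{ssNLS}
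In the remaining case, let $v_n$ be the velocity of $\omega_n$. We pass to the Lorentz frame with origin $(t_n,x_n)$ and velocity $v_n$, and we keep the notation $t,x,\phi,\Phi$. Constants may now depend on $v=\lim v_n$. Set
\begin{equation}\label{envelope}
T=\tfrac12\eps^2t,\quad X=\eps x,\quad \psi_n=\frac{e^{it}(\phi+i\phi_t)}{c_\Gamma\,\eps},\quad V_n=\frac{\phi}{c_\Gamma\,\eps}=\Re(e^{-it}\psi_n).
\end{equation}
In case (S), any compact set of $(T,X)$ is at distance $\gg1/\eps$ from the soliton for large $n$. By \eqref{Lip}, the energy on a time slice of such a set is $O(\eps)$. Hence $\psi_n$ is bounded in $L^\infty_TL^2_X$ there, with a bound independent of the set.

\smallskip\noindent
{\it A derivative bound.} Let $\ell,L\ge1$, and let $\chi$ be a cutoff to $|T|\le\ell$, $|X|\le L$. We apply Lemma \ref{lemvir} with $v=0$ and $r=1/\eps$. Using \eqref{linear}, we get for large $n$
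\[
\iint\chi\phi_x^2\,dx\,dt\lesssim\Big|\iint\chi_{tt}\Phi\,dx\,dt\Big|+\eps\ell\lesssim\eps\big(L\ell^{-1/3}+\ell\big).
\]
With $\ell=L^{3/4}$, this reads
\begin{equation}\label{morrey}
\iint_{|T|\le L^{3/4},\,|X|\le L}|\partial_XV_n|^2\,dX\,dT\lesssim L^{3/4}.
\end{equation}
By the Gagliardo-Nirenberg inequality, $V_n$ is bounded in $L^6_{\rm loc}(\R^2)$.

\smallskip\noindent
{\it The limiting equation.} Equation \eqref{KG} becomes
\begin{equation}\label{psin}
\partial_T\psi_n=2ie^{it}\Big(\partial_X^2V_n+\frac{ac_\Gamma}{\eps}V_n^2+bc_\Gamma^2V_n^3+O(\eps V_n^4)\Big).
\end{equation}
We rewrite the quadratic term. Let $V=V_n$, and let $V_s$ be its translate by $s$ in the variable $t$. Then
\[
\frac{e^{it}V^2}{\eps}=\frac{e^{it}}{2}(V-V_\pi)\frac{V+V_\pi}{\eps}-\frac\eps4\,\partial_T\int_0^\pi e^{i(t+s)}V_s^2\,ds,
\]
and \eqref{half} gives
\[
\frac{V+V_\pi}{\eps}=\int_0^\pi\sin s\;\big(ac_\Gamma V_s^2+\eps\,\partial_X^2V_s+O(\eps|V_s|^3)\big)ds .
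\]
Test \eqref{psin} against a function of $X$. By \eqref{morrey}, the terms with a factor $\eps$ are either $O(\eps)$ in $L^1_{\rm loc}(dT)$ or $T$-derivatives of quantities of size $O(\eps)$. The other terms are bounded in $L^2_{\rm loc}(dT)$. Hence, along a subsequence, $\psi_n(T)\rightharpoonup\psi(T)$ in $L^2_{\rm loc}$, locally uniformly in $T$, with $\psi\in L^\infty L^2$.

Mollifying in $X$ and using \eqref{morrey}, we see that $V_n-\Re(e^{-it}\psi)\to0$ in $L^2_{\rm loc}(\R^2)$. In particular $2e^{it}V_n\rightharpoonup\psi$, which gives \eqref{H1}. By interpolation the convergence also holds in $L^3_{\rm loc}$. Since $\int_0^\pi\sin s\,e^{-2is}ds=-\frac23$, averaging over the fast phase gives
\[
e^{it}V^3\rightharpoonup\tfrac38|\psi|^2\psi,\qquad \frac{e^{it}}2(V-V_\pi)\int_0^\pi\sin s\;V_s^2\,ds\rightharpoonup\tfrac18\big(4-\tfrac23\big)|\psi|^2\psi .
\]
As $c_\Gamma^2\Gamma=8$, the limit $\psi$ solves \eqref{NLS}. It lies locally in $L^2_TH^1_X\cap H^1_TH^{-1}_X$, and hence in $C(\R;L^2_{\rm loc})$.

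\smallskip\noindent
{\it Strong convergence.} For $\chi\in C_c^\infty(\R)$ let $I_n(T)=\eps^{-2}\int\chi(X)\,\e\,dX$. The energy identity gives $|I_n'|\lesssim\int|\chi'||\psi_n||\partial_XV_n|\,dX$, so the $I_n$ are equicontinuous. By \eqref{equip},
\begin{equation}\label{eformula}
\e=\phi^2+\phi_x^2+\tfrac14\Box(\phi^2)+O(|\phi|^3).
\end{equation}
Only the first term contributes to the weak limit of $I_n$. Hence
\begin{equation}\label{massconv}
I_n(T)\to\frac4\Gamma\int\chi|\psi(T)|^2\,dX\qquad\text{locally uniformly in }T .
\end{equation}
Since $I_n=\int\chi''\Phi\,dX$, \eqref{linear} shows that the limit changes by $O(\langle T\rangle^{2/3}\|\chi''\|_{L^1})$ between times $0$ and $T$. This gives \eqref{H2}, so Proposition \ref{proprig} applies to $\psi$. Moreover, \eqref{massconv} and the weak convergence imply, for all $K$,
\begin{equation}\label{strong}
\sup_{|T|\le1}\int_{|X|\le K}\big(|\psi_n-\psi|^2+\eps^{-2}\phi_x^2\big)\,dX\to0 .
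\end{equation}

\smallskip\noindent
{\it Return to the original frame.} We keep the origin at $(t_n,x_n)$. Let $\mathcal B=\mathcal B_{v_n}[\psi]$ and $h=\phi-\mathcal B$. For a smooth cutoff $\theta\ge0$, put
\[
k_n(t)=\eps^{-1}\int\theta(\eps x)\Big(\tfrac12(h_t^2+h_x^2+h^2)-F(\phi)\Big)dx .
\]
The term $F(\phi)$ contributes $O(\eps^{1/2})$. By \eqref{strong}, $\eps\int_{|t|\le1/\eps}|k_n|\,dt\to0$. In this region $\mathcal B_t=O(\eps)$ and $(\Box+1)\mathcal B=O(\eps^3)$. Therefore
\[
\dot k_n=-\eps^{-1}\int\Big(\eps\theta'h_th_x+\theta f(\phi)\mathcal B_t+\theta h_t(\Box+1)\mathcal B\Big)dx=O(\eps).
\]
It follows that $k_n(0)\to0$, which is (ii).

\section{The transformed problem and profiles at the soliton}\label{seccore}

We complete the proof of Proposition \ref{propprof} by treating case (S) with $\eps x_n$ bounded. Translating the profile, we may assume $x_n=0$. By \eqref{Lip} and \eqref{mono}, the hypothesis of Lemma \ref{lemflat} then holds with $\omega=(1,0)$. We take $t_n$ as the origin of time. Applying Lemma \ref{lemvir} to cutoffs supported away from $X=0$, we obtain \eqref{morrey} on $\{|X|\ge\rho\}$, for every fixed $\rho>0$, with a constant depending on $\rho$. We need a similar bound across the origin. Errors that are exponentially small in $1/\eps$ are omitted below.

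\subsection{The transformed equation}
The operator $\mathcal D=(\partial_x+\tanh x)(\partial_x+2\tanh x)$ satisfies
\[
\mathcal D\mathcal L=\mathcal L_0\mathcal D,\qquad \mathcal D^*\mathcal D=\mathcal L(\mathcal L+3),\qquad \mathcal D^*=\partial_x^2-3\tanh x\,\partial_x+2R,
\]
by direct computation. We define
\[
w=\mathcal Tu,\qquad \mathcal T=2(\mathcal L_0+3)^{-1}\mathcal D .
\]
The operator $\mathcal T$ is bounded on $L^2$ and on $H^1$, and $\mathcal T+2$ has a kernel of size $O(e^{-2|x-y|})$. As $x\to\pm\infty$, it approaches exponentially fast the Fourier multiplier $2(1\pm\partial_x)(2\mp\partial_x)^{-1}$, which equals $1$ at frequency zero. In particular, the bound \eqref{morrey} on $\{|X|\ge\rho\}$ passes from $u$ to $w$. We have
\begin{equation}\label{eqw}
(\Box+1)w=G_2+G_3,\qquad G_2=\mathcal T(3Qu^2),\quad G_3=\mathcal T(u^3).
\end{equation}
Since $u$ is even, $u=\alpha Y+\frac12\mathcal D^*\mathcal L_0^{-1}w$. Writing $\mathcal L_0^{-1}w=w+\partial_x\mathcal L_0^{-1}w_x$, we find
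\begin{equation}\label{inverse}
u=\alpha Y+Rw+\mathcal Kw_x,
\end{equation}
where $\mathcal K=\frac12((1+2R)\partial_x-3\tanh x)\mathcal L_0^{-1}$ has a kernel of size $O(e^{-|x-y|})$.

\begin{lem}\label{lemcore}
Let $\chi=\chi(T)$ be the square of a fixed smooth cutoff, and let
\[
N(t)=\|w_x(t)\|_{L^2(|x|\le1/\eps)},\qquad Z(t)^2=\alpha^2+\eps^2+\eps^{1/2}N .
\]
Then $|u|+|w|\lesssim Z$ for $|X|\le\frac12$, and
\[
\int\chi N^2\,dt\lesssim\eps,\qquad \int\chi(\alpha^2+Z^4)\,dt\lesssim\eps^2 .
\]
\end{lem}

\begin{proof}
The pointwise bound follows from Sobolev's inequality, \eqref{inverse} and $N\lesssim\eps^{1/2}$. Let $\mathcal N=\int\chi N^2dt$. By \eqref{alpha}, $\int\chi\alpha^2\lesssim\int\chi Z^4+\eps^3$. Since $\alpha^4\lesssim\eps\alpha^2$, we obtain
\begin{equation}\label{Z4}
\int\chi(\alpha^2+Z^4)\,dt\lesssim\eps^2+\eps\mathcal N .
\end{equation}
Let $\rho\le\frac18$ and $\zeta(x)=x\,\theta_{2\rho/\eps}(x)$, so that $\zeta'=1$ for $|X|\le\rho$. The virial identity for \eqref{eqw} is
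\[
\frac d{dt}\int\big(\zeta w_x+\tfrac12\zeta'w\big)w_t=-\int\zeta'w_x^2+\frac14\int\zeta'''w^2+\int(G_2+G_3)\big(\zeta w_x+\tfrac12\zeta'w\big).
\]
We integrate it against $\chi\,dt$. The left-hand side contributes $O(\eps+\eps^{1/2}\mathcal N^{1/2})$. The term with $\zeta'''$ and the integrals of $w_x^2$ over $\rho\le|X|\le1$ contribute $O_\rho(\eps)$. Since $|G_2|\lesssim Z^2e^{-|x|/2}$, and $\|G_3\|_{L^2}\lesssim\eps^{1/2}Z^2$ on the support of $\zeta$, the last integral is bounded by a multiple of
\[
Z^2N+Z^3+\rho\,\eps^{-1/2}Z^2N+\eps Z^2 .
\]
We use \eqref{Z4}, H\"older's inequality and $\int\chi\,dt\lesssim\eps^{-2}$ to get
\[
\mathcal N\le C_\rho\,\eps+C\big(\eps^{1/2}\mathcal N^{1/2}+\eps^{1/4}\mathcal N^{3/4}\big)+C(\rho+\eps^{1/2})\,\mathcal N .
\]
Fixing $\rho$ small gives $\mathcal N\lesssim\eps$.
\end{proof}

\subsection{The limit}
We define $\psi_n$ and $V_n$ by \eqref{envelope}, with $w$ in place of $\phi$. By Lemma \ref{lemcore}, \eqref{morrey} holds in full. The equation is
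\[
\partial_T\psi_n=2ie^{it}\big(\partial_X^2V_n+c_\Gamma^{-1}\eps^{-3}(G_2+G_3)\big),
\]
and $\eps^{-3}(G_2+G_3)$ is locally bounded in $L^2_TL^1_X$. As in Subsection \ref{ssNLS}, we obtain a limit $\psi$ with $V_n-\Re(e^{-it}\psi)\to0$ in $L^2_{\rm loc}$. By interpolation, this convergence also holds locally in $L^2_TL^\infty_X$. By \eqref{inverse} and Lemma \ref{lemcore}, in the same space
\[
(c_\Gamma\eps)^{-1}u-R(x)\Re(e^{-it}\psi)\to0 .
\]
Consequently $\eps^{-3}G_2$ is asymptotic to a constant multiple of $(\Re(e^{-it}\psi(T,0)))^2$ times the Dirac mass at $X=0$. This expression contains only the harmonics $0$ and $\pm2$, so $e^{it}\eps^{-3}G_2\rightharpoonup0$. For a test function $\chi(X)$, the functions $\mathcal T^*\chi$ are bounded and tend to $\chi$ for $X\ne0$. Hence $G_3$ gives the same cubic term as before. Thus $\psi$ solves \eqref{NLS} on the whole plane.

The proofs of \eqref{massconv}, \eqref{H2} and \eqref{strong} apply to $u$ away from $X=0$. In particular, $\psi$ is bounded, by Proposition \ref{proprig}. It remains to exclude concentration of energy at $X=0$. In place of \eqref{eformula} we have
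\[
\e^\natural=u^2+u_x^2+\tfrac14\Box(u^2)+O(Qu^2+|u|^3).
\]
By \eqref{inverse} and Lemma \ref{lemcore}, only the first term contributes to the weak limit. Hence \eqref{massconv} holds for $\e^\natural$ and the weight $\theta_{\rho/\eps}^2$, whose derivative is supported away from $X=0$. Next, $\alpha$ is bounded for all positive times and $t_n\ge\eps^{-2}$, so \eqref{alpha} gives $\alpha=O(\eps)$ at the times considered. Now \eqref{coer} yields
\[
\limsup_{n\to\infty}\ \eps^{-1}\|\theta_{\rho/\eps}\,\vec u_n(t_n)\|^2\lesssim\int_{|X|\le\rho}|\psi(0)|^2\,dX\lesssim\rho .
\]
Letting $\rho\to0$, we obtain (ii) with $v_n=0$. Proposition \ref{propprof} is proved.

\section{Proof of Theorem \ref{thm1}}\label{secthm1}

Fix a sequence in $\mathcal S$ whose values at $T=0$ are $L^2$-dense among those of all elements of $\mathcal S$. For each large integer $n$ we try the following choices. Let $\mathcal S_\eta$ consist of the first $n$ terms of the sequence, let $\delta_0=1/n$ and $v_*=1-1/n$, and let $\mathcal Z$ be the set of times given by Lemma \ref{lemcount} with $\Lambda=n$. In the original variables, $\mathcal Z$ consists of $O(n^{1/2}\eps^{-2})$ intervals of length $4n\eps^{-2}$. It has the required form if $C=n^2$.

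If the theorem fails, these choices fail for every $n$. We obtain solutions $u_n$, with $\eps_n\to0$, and times $t_n$ at which no admissible decomposition exists, although all the points $\eps^2(t_n,x)$, $x\in\R$, are $n$-flat.

Passing to subsequences, we select a maximal family of sequences $x_n^1,\dots,x_n^J$ such that
\[
\eps|x_n^j-x_n^k|\to\infty\quad(j\ne k),\qquad \int_{|x-x_n^j|\le1/\eps}u_n(t_n)^2\,dx\ge\frac{\eta\eps}4 .
\]
By \eqref{small}, $J\le4/\eta$. At each of these points alternative (ii) of Proposition \ref{propprof} holds, with velocities $v_n^j$ and a profile $\psi^j$. By Proposition \ref{proprig}, we can choose $\psi_j$ in our fixed sequence with $\|\psi_j(0)-\psi^j(0)\|_{L^2}$ as small as we wish. We define $h$ by \eqref{decomp} with these parameters.

Each packet is negligible at distances $\gg1/\eps$ from its center. Hence, on $|x-x_n^j|\le K/\eps$, the integral of $h_t^2+h_x^2+h^2$ at time $t_n$ is at most
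\[
\eps\big(C_j\|\psi_j(0)-\psi^j(0)\|_{L^2}^2+o(1)\big),
\]
where $C_j$ depends only on $\Gamma$ and $\lim v_n^j$, and not on $K$. If instead $\eps|y_n-x_n^j|\to\infty$ for all $j$, the maximality of the family gives
\[
\int_{|x-y_n|\le1/\eps}h(t_n)^2\,dx\le\big(\tfrac14\eta+o(1)\big)\eps .
\]
Thus \eqref{remainder} holds for large $n$. The conditions on $J$, $\psi_j$, $v_j$ and $x_j$ also hold for large $n$. This contradiction proves the theorem. \qed

\section{Proof of Theorem \ref{thm2}}\label{secthm2}

Let $A=\limsup_{t\to\infty}\|u(t)\|_{L^\infty}\le\delta$, and assume $A>0$. In this section we take $\eps=\max(\delta^2,A)$. It suffices to show that, along any sequence of solutions with $\delta\to0$,
\begin{equation}\label{goal}
A\le\sqrt{\Gamma/8}\;\mathcal E_0+o(\eps).
\end{equation}
Indeed, since $\mathcal E_0\lesssim\delta^2$, this forces $\eps\lesssim\delta^2$.

\subsection{Reduction to a solution at rest}
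Fix one solution, and take $t_k\to\infty$ and $x_k$ with $|u(t_k,x_k)|\to A$. In case (V), and in case (S) with $|x_k|\to\infty$, let $U$ be a weak limit of $u(t_k+\cdot,x_k+\cdot)$. It is a solution of type (V). In case (S) with $x_k$ bounded, let $U$ be a weak limit of $u(t_k+\cdot,\cdot)$. It is of type (S). In both cases $U$ is defined on $\R^2$, the convergence is locally uniform, and $\max|U|=A$. The energy $\mathcal E_0(U)$ is at most $\mathcal E_0$. This follows from lower semicontinuity, together with Lemma \ref{lemmono} if $|x_k|\to\infty$ in case (S), and with the positivity of $\e^\natural$ for large $|x|$ if $x_k$ is bounded.

By Lemma \ref{lemcount}, the points $\eps^2(t_k,x_k)$ are $\Lambda_k$-flat with $\Lambda_k\to\infty$. By Lemma \ref{lemflat}, the translates of $\wPhi$, normalized by constants, have a limit whose second differences in some direction $\omega$ are $O(\langle s\rangle^{2/3})$. If $U$ is of type (S), we can take $\omega=(1,0)$. By \eqref{hess1} and lower semicontinuity, the second differences of the potential of $U$ are not larger. Lemma \ref{lemflat}, applied to $U$ with $\Lambda\to\infty$, now gives
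\begin{equation}\label{eternal}
\big|\wPhi_U(z+s\omega)-\wPhi_U(z)-g_0s\big|\lesssim\langle s\rangle^{2/3}\qquad\text{for all }z\in\R^2,\ s\in\R .
\end{equation}

Let $U$ be of type (V). If $\omega$ were not timelike, \eqref{hess1} and \eqref{eternal} would imply $\partial_\omega^2\Phi_U=0$. Then $U_t+U_x$ or $U_t-U_x$ would vanish, so that $\Box U=0$ and $U=0$, contrary to $A>0$. Hence $\omega$ is parallel to $(1,v)$ with $|v|<1$. Letting $z$ tend to spatial infinity on both sides in \eqref{eternal}, and then $s\to\infty$, we see that $\int\p=v\int\e$. In the Lorentz frame of velocity $v$, the energy of $U$ is therefore $\gamma^{-1}\int\e\le\mathcal E_0$. We pass to this frame. There Proposition \ref{propconv} and Lemma \ref{lemflat} apply again, and give \eqref{eternal} with a constant independent of $v$.

We may thus assume that $u=U$ is defined on $\R^2$, that $\max|u|=A\le\eps$, and that \eqref{eternal} holds with $\omega=(1,0)$.

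\subsection{High frequencies}
Let $w=u$ in case (V), and $w=\mathcal Tu$ in case (S). Write $(\Box+1)w=G$. By \eqref{eternal}, the proofs of \eqref{morrey} and Lemma \ref{lemcore} apply around every point $(t_0,x_0)$ and for every $L\ge1$. Summing over dyadic $L$, we get
\begin{equation}\label{weighted}
\int_{|t-t_0|\le\eps^{-2}}\int\langle\eps(x-x_0)\rangle^{-4/5}\,w_x^2\,dx\,dt\lesssim\eps .
\end{equation}
Let $\tau=\vartheta\eps^{-2}$, with $\vartheta\in(0,1)$ fixed. Let $\chi(s)$ increase smoothly from $0$ to $1$ on $[t-\tau,t]$, and let $\langle\nabla\rangle=\mathcal L_0^{1/2}$. Duhamel's formula for $\chi w$ and an integration by parts give $w=w^{(1)}+w^{(2)}$, where
\begin{align*}
w^{(1)}(t)&=\int_{t-\tau}^t\chi(s)\frac{\sin((t-s)\langle\nabla\rangle)}{\langle\nabla\rangle}G(s)\,ds,\\
w^{(2)}(t)&=\int_{t-\tau}^t\Big(2\chi'(s)\cos((t-s)\langle\nabla\rangle)-\chi''(s)\frac{\sin((t-s)\langle\nabla\rangle)}{\langle\nabla\rangle}\Big)w(s)\,ds .
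\end{align*}

The kernel in $w^{(1)}$ is $\frac12J_0(\sqrt{y_+y_-})=O((y_+y_-)^{-1/4})$, where $y_\pm\in(0,2\tau)$ are null coordinates. The energy identity for $\e$, or for $\e^\natural$, shows that the integral of $u^2$ along any null line is $O(\eps)$. We bound the kernel by $\min(y_+,y_-)^{-1/2}$ and integrate first in the larger coordinate. Thus a source $O(|u|^3)$, or an average of its translates, contributes $O(\eps^2\tau^{1/2})$. The source $G_2=O(\eps^2e^{-|x|})$ contributes the same amount, because $\int_{|x|}^\tau(s^2-x^2)^{-1/4}ds\lesssim\tau^{1/2}$. Hence
\[
\|w^{(1)}\|_{L^\infty}\lesssim\vartheta^{1/2}\eps .
\]

Let $\mathbb P_k$ be the Littlewood-Paley projection to frequencies $|\xi|\approx k\ge\eps$. Then $\mathbb P_kw^{(2)}(t)$ is an average over $s$ of convolutions $K_s*w_x(s)$. By Plancherel's theorem,
\[
\|K_s\|_{L^2}\lesssim k^{-1/2},\qquad \|\eps xK_s\|_{L^2}\lesssim k^{-1/2}(k/\eps),
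\]
and so $\|\langle\eps x\rangle^{2/5}K_s\|_{L^2}\lesssim k^{-1/2}(k/\eps)^{2/5}$. By \eqref{weighted} and the Cauchy-Schwarz inequality, $\|\mathbb P_kw^{(2)}\|_{L^\infty}\lesssim\vartheta^{-1/2}\eps\,(k/\eps)^{-1/10}$. We sum over $k$ and choose $\vartheta=K^{-1/10}$. For each fixed $K\ge2$ and small $\eps$, this gives
\begin{equation}\label{high}
\|\mathbb P_{>K\eps}w\|_{L^\infty}\lesssim K^{-1/20}\eps .
\end{equation}

\subsection{End of the proof}
In case (S), \eqref{alpha} gives $\alpha=O(\eps^2)$, because $|u|\le\eps$ on $\R^2$. The operator $\mathcal K\partial_x$ is bounded on $L^\infty$, so \eqref{high} and Bernstein's inequality give $\mathcal Kw_x=o(\eps)$. As $|R|\le1$, \eqref{inverse} shows that $|u|\le|w|+o(\eps)$. This is trivially true in case (V).

We now let $\eps\to0$. We apply Subsection \ref{ssNLS} or Section \ref{seccore}, with $v_n=0$, at a point where $|u|=A$. The envelopes of $w$ converge weakly to a function $\psi$ as in Proposition \ref{proprig}. By \eqref{massconv} and its analogue for $\e^\natural$, and by Lemma \ref{lemmono} when the point is far from the soliton,
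\[
\tfrac4\Gamma\,\eps\,\|\psi(0)\|_{L^2}^2\le\mathcal E_0+o(\eps).
\]
Weak convergence determines the limit of $\eps^{-1}\mathbb P_{\le K\eps}w$ at the chosen point. We then let $K\to\infty$, using \eqref{high} and the continuity of $\psi$. This gives
\[
A\le c_\Gamma\,\eps\,\|\psi(0)\|_{L^\infty}+o(\eps)\le\tfrac12c_\Gamma\,\eps\,\|\psi(0)\|_{L^2}^2+o(\eps)\le\sqrt{\Gamma/8}\;\mathcal E_0+o(\eps),
\]
which is \eqref{goal}. \qed

\section{Supporting material}\label{secsupp}

\subsection{Multi-solitons at rest}
We recall the dressing construction; see \cite{ZS,TU}. Given distinct $\kappa_j>0$ and orthogonal projections $P_j$ of rank one in $\C^2$, let
\begin{equation}\label{BP}
\Theta(\lambda)=\prod_{j=1}^N\Big(I-\frac{2i\kappa_j}{\lambda+i\kappa_j}P_j\Big).
\end{equation}
For each $(T,X)$ there is a unique product $\Theta(T,X;\lambda)$ of this form, with the same $\kappa_j$ and with projections $P_j(T,X)$, such that
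\[
\Theta(T,X;\lambda)\,e^{-i(\lambda X+2\lambda^2T)\sigma_3}\,\Theta(\lambda)^{-1}
\]
is entire. The function $\psi=4\sum_j\kappa_j(P_j(T,X))_{12}$ solves \eqref{NLS}, and $\mathcal S$ is the set of solutions obtained in this way. One has $\Theta_X=-i\lambda[\sigma_3,\Theta]+\Psi\Theta$. The coefficient of $\lambda^{-1}$ in this equation gives $|\psi|^2=4\partial_X\sum_j\kappa_j(P_j)_{11}$. Therefore
\begin{equation}\label{solbounds}
|\psi|\le2\sum_j\kappa_j,\qquad \|\psi(T)\|_{L^2}^2\le4\sum_j\kappa_j .
\end{equation}

\subsection{An approximation lemma}
We use the following theorem of Potapov \cite{Po}. A holomorphic matrix function in the unit disc, with norm at most one and determinant not identically zero, is the product of a finite or infinite Blaschke-Potapov product, a multiplicative integral
\[
\int_0^{\mu}\exp\Big(\frac{z+e^{i\vartheta(s)}}{z-e^{i\vartheta(s)}}\,dE(s)\Big),
\]
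and a constant unitary matrix. Here $\vartheta$ is monotone, and $E$ is a nondecreasing Hermitian matrix function with $\operatorname{tr}E(s)=s$. The partial products and the Riemann products converge locally uniformly.

\begin{lem}\label{lempot}
Let $M$ be a $2\times2$ inner function in the upper half-plane that extends holomorphically across $\R\setminus\{0\}$ and to $\infty$, with $M(\infty)=I$. Assume that the zeros of $d=\det M$ are purely imaginary, and that $1-|d(i\kappa)|^2\le4s_0/\kappa$ for $\kappa>0$. Then $M$ is a limit, uniformly near $\infty$, of products \eqref{BP} with $\sum\kappa_j\le s_0$.
\end{lem}

\begin{proof}
The scalar inner function $d$ has the form
\[
d(\lambda)=e^{-i\mu/\lambda}\prod_j\frac{\lambda-i\kappa_j}{\lambda+i\kappa_j},\qquad\mu\ge0 .
\]
Letting $\lambda\to i\infty$, we find $\mu+2\sum\kappa_j\le2s_0$. We apply Potapov's theorem in the variable $z=\frac{\lambda-i}{\lambda+i}$. Comparing determinants shows that $e^{i\vartheta}=-1$ almost everywhere, so the integrand is $\exp(-i\,dE/\lambda)$. We diagonalize the increments of $E$ and use
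\[
\exp\Big(-\frac{2i\kappa}{\lambda}P\Big)=\lim_{k\to\infty}\Big(I-\frac{2i\kappa/k}{\lambda+i\kappa/k}P\Big)^k .
\]
Constant unitary factors can be moved to the right by conjugating the projections. Hence $M$ is a locally uniform limit, in the upper half-plane, of functions $\Theta_kU_k$, where $U_k$ is a constant unitary matrix and $\Theta_k$ is a product \eqref{BP} with $\sum\kappa_j\le s_0$. Decreasing the $\kappa_j$ slightly makes them distinct. The $\Theta_k$ are uniformly bounded near $\infty$, so by Vitali's theorem the convergence holds there as well. Evaluating at $\infty$ gives $U_k\to I$.
\end{proof}

The factor $e^{-i\mu/\lambda}$ is the one associated with the rogue waves of infinite order of \cite{BLM}. We do not exclude it, nor infinitely many eigenvalues. This is why the number of solitons in the elements of $\mathcal S_\eta$ depends on $\eta$.

\begin{thebibliography}{99}

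\bibitem{BJ} P. Bates and C. Jones, Invariant manifolds for semilinear partial differential equations, \emph{Dynamics Reported} 2 (1989).

\bibitem{BLM} D. Bilman, L. Ling and P. Miller, Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy, \emph{Duke Math. J.} 169 (2020).

\bibitem{BCS} P. Bizo\'n, T. Chmaj and N. Szpak, Dynamics near the threshold for blowup in the one-dimensional focusing nonlinear Klein-Gordon equation, \emph{J. Math. Phys.} 52 (2011).

\bibitem{BJM} M. Borghese, R. Jenkins and K. McLaughlin, Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).

\bibitem{CLL} G. Chen, J. Liu and B. Lu, Long-time asymptotics and stability for the sine-Gordon equation, arXiv:2009.04260.

\bibitem{DHN} R. Dashen, B. Hasslacher and A. Neveu, Particle spectrum in model field theories from semiclassical functional integral techniques, \emph{Phys. Rev. D} 11 (1975).

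\bibitem{De} J.-M. Delort, Existence globale et comportement asymptotique pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).

\bibitem{GGSZ} O. Gomide, M. Guardia, T. Seara and C. Zeng, On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} 240 (2025).

\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, \emph{Forum Math. Pi} 12 (2024).

\bibitem{IT} M. Ifrim and D. Tataru, Long time solutions for 1D cubic dispersive equations, Part II: the focusing case, \emph{Vietnam J. Math.} 52 (2024).

\bibitem{KSM} P. Kirrmann, G. Schneider and A. Mielke, The validity of modulation equations for extended systems with cubic nonlinearities, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 122 (1992).

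\bibitem{Ko} N. Korevaar, Convex solutions to nonlinear elliptic and parabolic boundary value problems, \emph{Indiana Univ. Math. J.} 32 (1983).

\bibitem{KM} M. Kowalczyk and Y. Martel, Asymptotic analysis of small energy breathers for the nonlinear Klein-Gordon equation, \emph{Ann. PDE} 12 (2026).

\bibitem{KMM1} M. Kowalczyk, Y. Martel and C. Mu\~noz, Nonexistence of small, odd breathers for a class of nonlinear wave equations, \emph{Lett. Math. Phys.} 107 (2017).

\bibitem{KMM2} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{KNS} J. Krieger, K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the one-dimensional NLKG equation, \emph{Math. Z.} 272 (2012).

\bibitem{LS} J. L\"uhrmann and W. Schlag, On codimension one stability of the soliton for the 1D focusing cubic Klein-Gordon equation, \emph{Comm. Amer. Math. Soc.} 4 (2024).

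\bibitem{MNO} S. Machihara, K. Nakanishi and T. Ozawa, Nonrelativistic limit in the energy space for nonlinear Klein-Gordon equations, \emph{Math. Ann.} 322 (2002).

\bibitem{Ma} V. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in \emph{What is Integrability?}, Springer, 1991.

\bibitem{PP} J. M. Palacios and F. Pusateri, Local energy control in the presence of a zero-energy resonance, arXiv:2401.02623.

\bibitem{Po} V. Potapov, The multiplicative structure of $J$-contractive matrix functions, \emph{Amer. Math. Soc. Transl.} (2) 15 (1960).

\bibitem{Re} C. Remling, The absolutely continuous spectrum of Jacobi matrices, \emph{Ann. of Math.} 174 (2011).

\bibitem{SY} J. Satsuma and N. Yajima, Initial value problems of one-dimensional self-modulation of nonlinear waves in dispersive media, \emph{Progr. Theoret. Phys. Suppl.} 55 (1974).

\bibitem{SK} H. Segur and M. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, \emph{Phys. Rev. Lett.} 58 (1987).

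\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).

\bibitem{TU} C.-L. Terng and K. Uhlenbeck, B\"acklund transformations and loop group actions, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{ZS} V. Zakharov and A. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, \emph{Soviet Phys. JETP} 34 (1972).

\end{thebibliography}

\end{document}
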